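\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,enumitem,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\lab}{\widehat d}
\title{A Nearly Linear Bound for Directed SSSP\\ in Intermediate-Density Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Exact single-source shortest paths (SSSP) in a directed graph with $n$ vertices, $m$ edges and arbitrary nonnegative real weights can be computed in $O((m+n\log^{3/4}n)(\log\log n)^3)$ expected time in the comparison-addition model. The algorithm is Las Vegas. Its time is within a factor $(\log\log n)^3$ of linear whenever $m\geq n\log^{3/4}n$; earlier bounds come this close only for $m\geq n\log n/(\log\log n)^{O(1)}$. For $m=\Theta(n\log^\alpha n)$ and every fixed $1/4<\alpha<1$, it improves those bounds by a power of $\log n$. At $\alpha=3/4$, the exponent of $\log n$ falls to $3/4$, from $1$ for Dijkstra's algorithm and $11/12$ for the best reported bound.
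\end{abstract}

\section{Introduction}
Consider a directed graph with $n$ vertices, $m$ edges and nonnegative real weights, and put $d=m/n$. With Fibonacci heaps, Dijkstra's algorithm solves SSSP in $O(m+n\log n)$ time~\cite{Dij,FT}. Duan, Mao, Mao, Shu and Yin~\cite{DMMSY} were the first to go below this on sparse directed graphs. Duan, Mao, Shu and Yin~\cite{DMSY} then reached
\begin{equation}\label{eq:dmsy}
O\bigl(n+m\sqrt{\log n}+\sqrt{mn\log n\log\log n}\bigr).
\end{equation}
Grishin and Zabokritskiy~\cite{GZ} and Cai~\cite{Cai} lower the $\log\log n$ factor for small $d$. The former paper also reports the bound of a public candidate algorithm called C-HD,
\begin{equation}\label{eq:chd}
O\bigl(n+m+m\log(m/n)+m^{1/3}(n\log n)^{2/3}\bigr).
\end{equation}
Our model is the one used for these results. A real number can be added to another or compared with another in one step, and nothing else can be done with it. Indices and counters occupy $O(\log(n+m))$-bit words. We also use fair random bits.

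Bounds \eqref{eq:dmsy} and \eqref{eq:chd} save on vertices by charging more to edges. At $d=\log^\alpha n$ with $\alpha<1$, each edge pays a power of $\log n$. In undirected graphs the two costs can be separated: Gholami and Hajiaghayi~\cite{GH} obtain $O(m+n\log\log\log n)$ expected time. We separate them in directed graphs, up to powers of $\log\log n$.

\begin{theorem}\label{thm:main}
There is a randomized algorithm that, given a directed graph with nonnegative real edge weights and a source, always returns the exact distances and a shortest-path tree on the reachable vertices. On every input its expected time in the comparison-addition model is
\begin{equation}\label{eq:main}
O\bigl((m+n\log^{3/4}n)(\log\log n)^3\bigr).
\end{equation}
Zero weights, ties, loops and parallel edges are allowed, and the bound does not depend on the ratio of the weights.
\end{theorem}

\begin{corollary}\label{cor:powers}
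For fixed $1/4<\alpha<1$ and $m=\Theta(n\log^\alpha n)$, the expected time is $n(\log n)^{\max\{\alpha,3/4\}+o(1)}$. This is smaller than each of $m+n\log n$, \eqref{eq:dmsy} and \eqref{eq:chd} by a factor $(\log n)^{\Omega(1)}$.
\end{corollary}

The theorem has two limits. It gives no improvement for $d\leq\log^{1/4}n$, so it does not break the $\sqrt{\log n}$ bound for $m=O(n)$. Its edge term is also not exactly linear.

The recursion with bounded and interrupted calls comes from~\cite{DMMSY}. Local searches that stop on contact, and groups formed from pieces of the resulting forest, come from~\cite{DMSY}, following Duan, Lyu, Wu and Xie~\cite{DLWX}. Merging worklists block by block is an idea of C-HD, which we know from its description in~\cite{GZ}. We prove the versions that we need, and no proof depends on C-HD. The new ingredient is a way to keep a vertex out of the worklist while many of its edges are still going to matter. It uses a local-minimum rule like Luby's~\cite{Luby} and counters of the rent-or-buy kind~\cite{KMRS}.

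Section~\ref{sec:overview} outlines the algorithm, and Sections~\ref{sec:rules} and~\ref{sec:recursion} specify it and prove it correct. Sections~\ref{sec:anchors} and~\ref{sec:groups} count its operations, and Section~\ref{sec:time} sums them. Section~\ref{sec:compare} compares the bounds, and Section~\ref{sec:conclusion} lists open questions.

\section{The shortest-path algorithm}\label{sec:overview}
Let $k\approx\log^{1/4}n$. Degree reduction leaves $N$ vertices of degree at most $\Delta=k^3$, and our aim is to spend about $\Delta$ per vertex. The recursion has at most $k^4$ levels. A call handles an interval of distances, and a worklist record pays for each call that receives it. We can therefore afford, at each level, about $N/k$ records.

Local searches give this reduction for vertices with few relevant edges. Every $k^2$ levels, a search from a waiting vertex either exhausts its part of the interval or joins a tree of at least $k$ vertices. The vertices in one piece of the tree share a record. Two things disturb this arrangement: an edge may improve a label, and a tree edge may have its endpoints sent to different calls. Each costs about $k^2$. Paying this for every edge is too much. We can pay it for about $k$ edges per vertex.

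The remaining edges are themselves a resource. If the label of $v$ is going to be improved many more times, then many in-neighbors of $v$ have their distances in the current interval. If searches are going to pass through many more edges out of $v$, then its lightest remaining out-edges lead into the current interval. In both cases a random sample of $N/k$ \emph{hubs} is likely to contain such a neighbor. So $v$ registers its label at some adjacent hubs, its \emph{anchors}, and keeps a record only while its label is the least at all of them. A hub has one least label. Hence at most one record per hub of the interval belongs to a vertex of either kind.

The algorithm knows neither which neighbors lie in the interval nor how many edges will matter later. It guesses, and revises the guess with counters. A vertex whose record has been received by $\Delta$ calls moves toward local search. A vertex that uses too many edges moves back. A move back proves, after the fact, that the earlier $\Delta$ calls were paid for by hubs. Incoming edges need one more device, because registering every new label at every adjacent hub would be too slow. A vertex with frequent improvements uses a sparser sample.

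\subsection{Parameters and output}
Logarithms have base two. Let $k$ be the least power of two with $k^4\geq\log n$, and put
\[
\lambda=\log k,\qquad \Delta=k^3,\qquad h=k^2,\qquad \kappa=8k\lambda,\qquad M=k^{12}.
\]
We assume that $n$ exceeds an absolute constant; smaller inputs go to Dijkstra's algorithm.

Delete loops and keep a lightest edge for each ordered pair. As in~\cite{DMSY}, replace each vertex by a zero-weight directed cycle of ports, with at most $\Delta-1$ original edges at each port. A vertex that needs one port gets no cycle. The resulting \emph{routing graph} is simple, has in- and out-degree at most $\Delta$, and has $N=n+O(m/\Delta)$ vertices. Each port has the distance of its original vertex. Let $H$ be the least integer with $M^H\geq N^2$. Since $N=O(n^2)$, we have $H\leq k^4$.

\begin{algorithm}[ht]
\caption{Single-source shortest paths}\label{alg:driver}
\begin{algorithmic}[1]
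\State Build the routing graph, and let $s$ be a port of the source
\State Sort each outgoing list by weight, breaking ties by head
\State Draw the ranks of Section~\ref{sec:ranks} and prepare the anchor lists
\State Make $s$ pending, and put its record in a block with separator $\infty$
\State Run Algorithm~\ref{alg:call} at level $H$ on this block
\State If that call aborts, return the output of Dijkstra's algorithm
\State Read the distance of each original vertex at one of its ports
\State Return these distances and a search tree of the tight original edges
\end{algorithmic}
\end{algorithm}

Here an edge is tight if the distance of its tail plus its weight equals the distance of its head. Everything outside the recursive call takes $O(m+N\Delta\lambda)$ time. Section~\ref{sec:time} shows that the top call does not abort.

\section{Path labels, anchors and local searches}\label{sec:rules}

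\subsection{Keys and vertex states}
A walk from $s$ to $v$ has the \emph{key} $(\text{length},\text{number of edges},v)$, ordered lexicographically. Let $\delta(v)$ be the least such key, or $\infty$ if there is none. If $x$ is a key at $y$ and $e$ leaves $y$, write $x\oplus e$ for the key of the extended walk. Then $x\oplus e>x$, and these extensions increase along the sorted list of $y$. Every reachable $z\neq s$ has an edge $e=(y,z)$ with $\delta(z)=\delta(y)\oplus e$.

The \emph{label} $\lab(v)$ is the key of some walk, or $\infty$. It never increases, and it is \emph{exact} if it equals $\delta(v)$. A vertex with a finite label is \emph{pending}, \emph{parked} or \emph{settled}. Each call $X$ of the recursion has a key bound $B_X$, and a parked vertex belongs to a running call. There is also a nondecreasing \emph{clock} $\mu$, initially $\delta(s)$. We maintain three conditions.
\begin{enumerate}[label=(I\arabic*)]
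\item Pending labels are at least $\mu$, and every $v$ with $\delta(v)<\mu$ has an exact label.
\item A settled vertex $y$ has an exact label at most $\mu$, and $\lab(z)\leq\lab(y)\oplus e$ for every edge $e=(y,z)$.
\item If $y$ is parked by $X$, then $\lab(z)\leq\lab(y)\oplus e$ for every edge $e=(y,z)$ with $\lab(y)\oplus e<B_X$.
\end{enumerate}
A vertex is \emph{past} if its label is below $\mu$. By (I1), this is equivalent to $\delta(v)<\mu$, and a past vertex stays past.

To \emph{settle} $y$, mark it settled and examine each edge $e=(y,z)$. If $\lab(y)\oplus e<\lab(z)$, give $z$ this label and make it pending. We call this an \emph{update} of $z$. Each edge causes at most one update.

\subsection{Ranks and bad vertices}\label{sec:ranks}
Give the vertices independent ranks, with $\Pr[\text{rank}\geq i]=2^{-i}$ for $0\leq i\leq3\lambda$. A \emph{hub} is a vertex of rank at least $\lambda$. Put
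\[
a_i=8\lambda2^i,\qquad t_i=6\Delta/2^i+8\lambda .
\]
For the analysis only, call $v$ \emph{bad} if one of the following holds.
\begin{enumerate}[label=(B\arabic*)]
\item For some $\lambda\leq i\leq3\lambda$, more than $t_i$ in-neighbors of $v$ have rank at least $i$.
\item For some $\lambda-1\leq i<3\lambda$, at least $a_i$ in-neighbors $u$ have $\delta(u)<\delta(v)$, and none of the $a_i$ with the largest such keys has rank at least $i+1$.
\item For some key $x$, at least $\kappa$ edges out of $v$ have a head $z$ with $\delta(z)\geq x$, and none of the first $\kappa$ such edges leads to a hub.
\end{enumerate}

\begin{lemma}\label{lem:bad}
The number $Y$ of vertices that are hubs or bad has expectation at most $2N/k$.
\end{lemma}
\begin{proof}
The sets of neighbors in (B1)--(B3) are fixed by the input. In (B1), $t_i$ is at least six times the mean, so the Chernoff bound gives probability at most $2^{-t_i}\leq k^{-8}$ for each $i$. In (B2), each $i$ fails with probability at most $\exp(-a_i/2^{i+1})\leq k^{-4}$. In (B3), at most $\Delta+1$ sets arise as $x$ varies, and each fails with probability at most $e^{-\kappa/k}\leq k^{-8}$. The sum is at most $1/k$, which is also the probability of being a hub.
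\end{proof}

\subsection{Modes and scales}\label{sec:modes}
Every vertex is \emph{narrow} or \emph{wide}, and has a \emph{scale} $i\in\{\lambda-1,\ldots,3\lambda\}$. It also has a list $E(v)$, consisting of the first $\kappa$ outgoing edges whose heads were not past when the list was made, or all of them if there are fewer. Initially every vertex is narrow, has scale $3\lambda$, and has a fresh list.

Calls will \emph{visit} certain pending vertices (Section~\ref{sec:procedure}). Modes and scales change by the following rules.
\begin{enumerate}[label=(R\arabic*)]
\item When $v$ has had $\Delta$ visits while narrow since its scale was last set, its scale decreases by one.
\item When $v$ has had $a_i$ updates while narrow since its scale was last set to $i$, its scale increases by one.
\item A failed local search can make a narrow vertex wide (Section~\ref{sec:search}).
\item When $v$ has had $\Delta$ visits since it last became wide, it becomes narrow and $E(v)$ is made afresh.
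\end{enumerate}
Narrow vertices of scale $\lambda-1$ will never be visited, and $a_{3\lambda}>\Delta$. The scale therefore stays in its range.

\subsection{Records for pending vertices}\label{sec:records}
The worklist contains \emph{records}, each carrying the label of a pending vertex. A pending vertex is represented in one of two ways.

A narrow vertex of scale $\lambda-1$ is \emph{grouped}. It belongs to a group of fewer than $3k$ such vertices, kept in a list sorted by label. A nonempty group has one record, which carries its least label.

Every other pending vertex is \emph{anchored}, with the following anchors.
\begin{itemize}
\item A narrow vertex of scale $i\geq\lambda$ uses its in-neighbors of rank at least $i$. If there are more than $t_i$, it uses the first $t_i$.
\item A wide vertex uses one anchor: the head of its first outgoing edge that leads to a hub that is not past. It has no anchor if there is no such edge. The edge is found by a pointer that only moves forward.
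\end{itemize}
All anchors are hubs. Each hub keeps a binary heap of the pending vertices anchored at it, ordered by label. An anchored vertex has a record exactly when it is the minimum in the heaps of all its anchors. This includes the case of no anchors. To maintain the rule, each vertex counts the heaps in which it is present but not the minimum.

A vertex makes an \emph{entry} when it becomes pending. It leaves the representation and makes a new entry whenever its label, mode, scale or wide anchor changes while it is pending. The wide anchor is chosen at entry, so it may be past later. A grouped vertex enters as a group of one.

A hub's heap has at most $2\Delta$ members, and one insertion or removal changes the minimum status of at most one other vertex. Thus an entry with $t$ anchors, together with the later exit, causes $O(1+t)$ record operations and $O((1+t)\lambda)$ other work. In both representations,
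\begin{equation}\label{eq:min}
\text{the least pending label is carried by a record.}
\end{equation}

\subsection{Local searches}\label{sec:search}
Some calls $X$ run searches from a list of grouped \emph{sources} with labels below $B_X$. The searches build a forest $F$, initially empty. A source is skipped if it is already in $F$ or is no longer grouped.

The search from $v$ is Dijkstra's algorithm on temporary values, starting with the value $\lab(v)$ at $v$. Suppose that it extracts $y$ with value $x$. Call $y$ a \emph{leaf} if it is wide, or if
\begin{equation}\label{eq:overflow}
|E(y)|=\kappa\quad\text{and}\quad x\oplus e<B_X\text{ for the last edge $e$ of }E(y).
\end{equation}
No edges of a leaf are examined. Otherwise $y$ is \emph{scanned}: for each $e=(y,z)$ in $E(y)$, the value $x\oplus e$ is offered to $z$, provided that
\[
x\oplus e<B_X\quad\text{and}\quad x\oplus e\leq\lab(z).
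\]
The source and the vertices that receive offers are \emph{reached}. The edges of the first offers form a tree on them.

The search \emph{succeeds} and stops as soon as it reaches a vertex of $F$ or has reached $k$ vertices. Its tree is then added to $F$, and no label, state or mode changes. It \emph{fails} if its queue empties first. In that case every reached vertex takes its temporary value as its label. The scanned vertices become parked by $X$. The leaves become pending, and any narrow leaf becomes wide. With a Fibonacci heap, the search itself takes $O(\kappa)$ time per reached vertex.

Each component of $F$ has at least $k$ vertices. A tree with at least $k$ vertices can be divided in linear time into edge-disjoint subtrees, each with at least $k$ and fewer than $3k$ vertices~\cite{DLWX}. Divide $F$ into such \emph{pieces}. Every source that is still grouped lies in $F$, since a failed search parks or widens its own source. Assign each of these sources to one piece containing it. The sources assigned to a piece form a new group. This regrouping does not count as an entry.

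\begin{lemma}\label{lem:search}
Suppose that (I1)--(I3) hold before a search in $X$. Every reached vertex $z$ satisfies $\mu\leq\delta(z)<B_X$ and is not settled, and (I1)--(I3) hold afterwards.
\end{lemma}
\begin{proof}
Temporary values are keys of walks and lie in $[\mu,B_X)$. A reached vertex has a label at least its temporary value, so it is not past. Offers are strictly above $\mu$, so no settled vertex receives one. It remains to check (I3) for a vertex $y$ scanned with value $x$ in a failed search. Let $e=(y,z)$ satisfy $x\oplus e<B_X$.

Suppose that $e\notin E(y)$. Since \eqref{eq:overflow} is false, $e$ was omitted from the list because $z$ was past, and then $\lab(z)<\mu\leq x\oplus e$. Suppose instead that $e\in E(y)$. Then either $\lab(z)<x\oplus e$ already, or this value was offered to $z$, whose new label is at most the offer.
\end{proof}

\section{The bounded recursive search}\label{sec:recursion}

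\subsection{Worklist blocks}
The records are stored in a sequence of unsorted \emph{blocks} with increasing separators. A record belongs to the first block whose separator exceeds its key. Each running call owns a consecutive segment of the sequence, and the innermost call owns the front segment. A new or changed record goes directly to its block, whichever call owns that block.

A call at level $j$ starts with the front block, which has between $1$ and $M^j$ records. These records are its \emph{input}, and the separator is its bound. Thus the input contains every record below the bound. The call splits its front block at medians until the block is small enough for a child. If the call is interrupted, it gives its blocks to its parent.

\begin{proposition}\label{prop:blocks}
Let $R$ be the number of record insertions during Algorithm~\ref{alg:driver}, and let $I$ be the total input size of all calls. All worklist operations together take $O(\lambda(R+I))$ time.
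\end{proposition}
Appendix~\ref{app:blocks} gives the implementation and the proof. Moving a block between calls does not count as inserting its records.

\subsection{The recursive procedure}\label{sec:procedure}
A call whose level is a multiple of $h$ is a \emph{checkpoint}. Algorithm~\ref{alg:call} states the procedure. The lists in its first three lines describe the state at the start of the call. Later changes to records do not alter them.

\begin{algorithm}[ht]
\caption{A call $X$ at level $j\geq1$, with bound $B_X$}\label{alg:call}
\begin{algorithmic}[1]
\State List the wide vertices that have input records and past anchors
\State List all other anchored vertices that have input records
\State List the groups that have input records
\State Give each vertex of the first list a new entry, advancing its anchor
\State \emph{Visit} each vertex of the second list, applying (R1) or (R4) if due
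\If{$X$ is a checkpoint}
 \State Remove from the listed groups all members with labels below $B_X$
 \State Search from these sources and form the new groups \Comment{Section~\ref{sec:search}}
\EndIf
\Loop
 \State Discard empty blocks from the front of the segment of $X$
 \If{$X$ owns no block}
  \State $\mu\gets B_X$; settle the vertices parked by $X$
  \State \Return \emph{completed}
 \EndIf
 \If{at least $M^{j+1}$ records have been inserted since $X$ began}
  \State Settle the past vertices parked by $X$, and make its other parked vertices pending
  \State Give the remaining blocks to the parent
  \State \Return \emph{aborted}
 \EndIf
 \State Halve the front block repeatedly until it has at most $M^{j-1}$ records
 \If{$j=1$}
  \State Let $v$ be the vertex of the front record; $\mu\gets\lab(v)$; settle $v$
 \Else
  \State Make a call at level $j-1$ on the front block
 \EndIf
\EndLoop
\end{algorithmic}
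\end{algorithm}

Sources stay pending while they are being regrouped. Their records are restored before the loop begins, so \eqref{eq:min} holds whenever the loop uses it.

\subsection{Correctness of the recursive return}
Let $\mu_X$ be the clock at the start of $X$, and define
\[
V_X=\{v:\mu_X\leq\delta(v)<B_X\}.
\]

\begin{theorem}\label{thm:return}
For every choice of ranks, (I1)--(I3) are maintained and every call returns. Moreover:
\begin{enumerate}
\item Every vertex reached by a search or settled during $X$ lies in $V_X$. So does every vertex that is pending with a label below $B_X$ at the start of $X$.
\item If $X$ completes, each of those pending vertices is settled by the time it returns.
\item If $X'$ is a descendant of $X$, then $V_{X'}\subseteq V_X$. If two calls complete and neither is a descendant of the other, their sets are disjoint.
\end{enumerate}
If the top call completes, all labels are exact.
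\end{theorem}
\begin{proof}
Let $X$ be the innermost running call. We first claim that a vertex $z$ is exact if $\delta(z)<B_X$ and $\delta(z)$ is at most every pending label. Otherwise take the first inexact vertex $z'$ on an optimal walk to $z$. Its predecessor $y$ is exact, and $\lab(y)<\delta(z')\leq\delta(z)$, so $y$ is not pending. The bounds of running calls are at least $B_X$. Hence (I2) or (I3) makes $z'$ exact, a contradiction.

At level one, \eqref{eq:min} shows that $v$ has the least pending label. By the claim, $v$ and all vertices with smaller keys are exact. Moving the clock and settling $v$ preserve the invariants.

If $X$ owns no block, \eqref{eq:min} shows that no pending label is below $B_X$. The claim then justifies $\mu\gets B_X$ and shows that the vertices parked by $X$ are exact. If $X$ aborts, it settles only past vertices, which are exact, and the vertices that it makes pending have labels at least $\mu$. In both cases, (I3) shows that settling a parked vertex causes updates only to keys at least $B_X\geq\mu$. Lemma~\ref{lem:search} covers the searches, and the other steps change no label.

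Bounds are nested and the clock never decreases. A pending vertex is not past. Together with Lemma~\ref{lem:search}, these facts give item~1 and the inclusion in item~3. A completed call leaves the clock at its bound, which gives disjointness. For item~2, such a vertex is not pending when $X$ completes. If it was parked during $X$, it was parked by $X$ or a descendant, and no call leaves a parked vertex behind.

By induction on the level, each iteration of the loop ends, and it settles a vertex or inserts a record. So every call returns. Completion of the top call sets $\mu=\infty$, and (I1) applies.
\end{proof}

In particular, a vertex lies in $V_X$ for at most one completed call $X$ per level. Aborted calls are handled by a different bound. Let $A$ be their total input size. An aborted call at level $j$ has at most $M^j$ input records and contains at least $M^{j+1}$ insertions. Calls at one level are disjoint in time, so
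\begin{equation}\label{eq:abort}
A\leq HR/M\leq R/k^8.
\end{equation}

\section{The cost of anchored vertices}\label{sec:anchors}
All bounds in this section and the next hold for every choice of ranks.

\subsection{Paid visits}
Call a visit to $v$ by $X$ \emph{paid} if $X$ aborts, or $v$ is bad, or $X$ completes and $v$ has an anchor in $V_X$ at the start of $X$. Let $\Pi$ be the number of paid visits.

\begin{lemma}\label{lem:paid}
$\Pi\leq A+HY$.
\end{lemma}
\begin{proof}
Aborted calls make at most $A$ visits. A vertex visited by $X$ lies in $V_X$, so completed calls visit a bad vertex at most $H$ times. At the start of $X$, each visited vertex is the minimum at all its anchors. A hub in $V_X$ is therefore an anchor of at most one visited vertex. Each hub lies in $V_X$ for at most $H$ completed calls.
\end{proof}

A \emph{stay} of $v$ is a maximal period with a fixed scale. A \emph{wide period} is a maximal period in which $v$ is wide. The next two lemmas are the main step: whenever a counter shows that a move toward local search was premature, the visits that caused the move were paid.

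\begin{lemma}\label{lem:in}
Suppose that (R1) lowers the scale of $v$ from $i+1$ to $i$, and that (R2) later raises it from $i$ to $i+1$. Then the $\Delta$ visits that caused the decrease are paid.
\end{lemma}
\begin{proof}
Let $X$ make one of these visits. We may assume that $X$ completes and that $v$ is not bad. By Theorem~\ref{thm:return}, $v$ is settled before $X$ returns. Hence the $a_i$ updates that cause the increase all occur during $X$.

They come from $a_i$ distinct in-neighbors, each settled during $X$ and hence in $V_X$. When such a neighbor $u$ is settled, $\delta(u)\leq\mu$. The label of $v$ is not yet exact, so $\delta(v)\geq\mu$ by (I1). Thus at least $a_i$ in-neighbors have keys in $[\mu_X,\delta(v))$.

It follows that the $a_i$ in-neighbors named in (B2) all lie in $V_X$. One of them has rank at least $i+1$. At the visit, $v$ was narrow with scale $i+1$, and its anchor list was not truncated, since (B1) is false. This neighbor was therefore an anchor of $v$.
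\end{proof}

\begin{lemma}\label{lem:out}
Suppose that (R4) makes $v$ narrow, and that $v$ later becomes wide again. Then the $\Delta$ visits of the earlier wide period are paid.
\end{lemma}
\begin{proof}
Again let a completed call $X$ make one of the visits, and assume that $v$ is not bad. Consider the search that next makes $v$ wide. It reaches $v$, so it runs before $v$ is settled, in $X$ or a descendant. By \eqref{eq:overflow}, the list $E(v)$ made at the end of the earlier period has $\kappa$ edges. Moreover, some key $x$ of a walk to $v$ satisfies $x\oplus e<B_X$ for all $e\in E(v)$.

Since (B3) is false, an edge $e\in E(v)$ leads to a hub. This hub was not past when the list was made, so it was not past at any time before the visit. The anchor pointer of $v$ had therefore not passed $e$. At the visit, $v$ had an anchor $z$, given by an edge $e'$ no later than $e$ in the sorted list. Hence
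\[
\delta(z)\leq x\oplus e'\leq x\oplus e<B_X.
\]
Also $z$ was not past at the start of $X$, because a wide vertex with a past anchor is not visited. So $z\in V_X$.
\end{proof}

Put
\begin{equation}\label{eq:gamma}
\Gamma=N\lambda+\Pi/\Delta.
\end{equation}

\begin{corollary}\label{cor:stays}
There are $O(\Gamma)$ stays and wide periods in total, and $O(\Gamma\Delta)$ visits.
\end{corollary}
\begin{proof}
Scales start at their maximum. Match each increase from $i$ to $i+1$ with the latest preceding decrease of the same vertex from $i+1$ to $i$. Different increases get different decreases, so Lemma~\ref{lem:in} allows at most $\Pi/\Delta$ increases. At most $2\lambda+1$ decreases per vertex are unmatched. By Lemma~\ref{lem:out}, each wide period of a vertex except the last has $\Delta$ paid visits. Finally, a stay contains at most $\Delta$ visits in narrow mode, and a wide period contains at most $\Delta$ visits.
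\end{proof}

\subsection{Entries}
\begin{lemma}\label{lem:entries}
The number $\sigma$ of grouped entries is $O(\Gamma k\lambda+k^2A)$, and at most $\sigma$ searches fail. The sum of $1+t$ over all anchored entries, where $t$ is the number of anchors, is $O(\Gamma\Delta\lambda+k^5A)$. Records of anchored vertices occur $O(\Gamma\Delta)$ times in inputs.
\end{lemma}
\begin{proof}
Apart from the first entry of $s$, an entry is caused by an update, a change of scale, rule (R4), an anchor advance, a failed search, or an abort.

An aborted call has fewer than $3k$ sources per input record, and each search parks fewer than $k$ vertices. Aborts therefore cause at most $3k^2A$ entries, each with at most $\Delta$ anchors. Rule (R4) causes $O(\Gamma)$ entries, again with at most $\Delta$ anchors each. Anchor advances and failed searches cause only wide entries.

Updates and scale changes cause at most $1+\min\{a_i,\Delta\}$ narrow entries in a stay at scale $i$. For $i=\lambda-1$ this is $O(k\lambda)$, which gives the bound on $\sigma$. For $i\geq\lambda$, their contribution to the sum is at most
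\[
(1+\min\{a_i,\Delta\})(1+t_i)=O(\Delta\lambda).
\]
After a failed search its source is no longer grouped, and it can become grouped again only by an entry. So at most $\sigma$ searches fail.

A wide entry has at most one anchor. Updates and anchor advances each cause at most $N\Delta$ wide entries, and failed searches cause at most $k\sigma$. Adding the contributions proves the second bound. Finally, each input record of an anchored vertex leads to a visit or an anchor advance.
\end{proof}

\section{The cost of groups and searches}\label{sec:groups}
A group can be received by several calls at one level if its members have distant keys. We charge this to edges of its piece. Let $X$ be a completed checkpoint at level $j$. Call an edge of its forest \emph{separated in $X$} if some completed call $X'$, with level in $[j-h,j)$, has exactly one endpoint of the edge in $V_{X'}$.

\begin{lemma}\label{lem:separated}
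The number of separated edges, summed over all completed checkpoints, is $O(\Gamma\kappa)$.
\end{lemma}
\begin{proof}
Every forest edge belongs to a list $E(y)$. There are $N$ initial lists and at most one more per wide period, so only $O(\Gamma\kappa)$ distinct edges are ever used. We show that each is separated at most once.

Suppose that an edge lies in the forests of two completed checkpoints. Both of their sets contain its endpoints. By Theorem~\ref{thm:return}, one checkpoint $X''$ is a descendant of the other, $X$. If $X$ has level $j$, then $X''$ has level at most $j-h$. Let $X'$ be a completed call of level at least $j-h$ whose set contains one endpoint. That set meets $V_{X''}$, so $X'$ is $X''$ or an ancestor of it, and $V_{X'}$ contains both endpoints. Thus the edge is not separated in $X$. It can be separated only in the deepest completed checkpoint that uses it.
\end{proof}

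\begin{lemma}\label{lem:groups}
Checkpoints form $O(Nk+kA)$ groups. Group records occur $O(\Gamma\Delta\lambda+k^4A)$ times in inputs.
\end{lemma}
\begin{proof}
The forest of a checkpoint $X$ lies in $V_X$, and each piece has at least $k-1$ edges. There are at most $H/h\leq k^2$ checkpoint levels. Completed checkpoints therefore form at most $k^2N/(k-1)=O(Nk)$ pieces. Aborted checkpoints have at most $3kA$ sources.

Inputs of aborted calls contribute at most $A$ occurrences. Charge each other occurrence to the member whose label the record carries. Fix a vertex $v$ and one period of its membership in one group. Its label is constant during this period. The completed calls charged to it all have $v$ in their sets, so they are nested.

Suppose that $X$ and its descendant $X'$ are both charged, and that a multiple $j$ of $h$ satisfies $\operatorname{level}(X')<j\leq\operatorname{level}(X)$. The level-$j$ ancestor of $X'$ begins while $v$ is in the group, with a label below its bound. It receives the group's record and removes $v$ before $X'$ begins, a contradiction. So at most $h$ calls are charged to one period. Groups of one created by entries, and groups formed by aborted checkpoints, therefore contribute at most $h(\sigma+3kA)$.

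Now consider a group formed by a completed checkpoint $X$ at level $j$. It disappears before $X$ returns. By the preceding argument, its record is received only at levels in $[j-h,j)$. Fix one such level. The completed calls at this level have disjoint sets, and each call that receives the record has a member of the group in its set. Delete the separated edges from the group's piece. Each remaining component lies inside or outside each of these sets. The number of receiving calls is thus at most one plus the number of separated edges of the piece.

Pieces are edge-disjoint. Summing over levels and pieces, with Lemma~\ref{lem:separated}, gives $h\cdot O(Nk+\Gamma\kappa)$ occurrences. Substituting $h=k^2$ and the bound on $\sigma$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:searchcost}
Local searches and regrouping take $O(\Gamma\Delta\lambda^2+k^5A)$ time, apart from entries, exits and worklist operations.
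\end{lemma}
\begin{proof}
A search reaches at most $k$ vertices and takes $O(k\kappa)$ time. By Lemma~\ref{lem:entries}, failed searches take $O(\sigma k\kappa)=O(\Gamma\Delta\lambda^2+k^4\lambda A)$ time. All searches and regrouping in aborted calls take $O(k^2\kappa A)$ time.

In a completed checkpoint $X$, each successful search reaches at most one vertex of the earlier forest, and its source is new to the forest. Together these searches reach at most $2|V_X|$ vertices, counted with multiplicity. There are at most $|V_X|$ sources. Searching, partitioning and sorting the new groups thus take $O(\kappa|V_X|)$ time. The sum over completed checkpoints is $O(k^2N\kappa)=O(N\Delta\lambda)$.
\end{proof}

\section{The running time}\label{sec:time}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Theorem~\ref{thm:return} gives exact labels when the top call completes, and the driver uses Dijkstra's algorithm otherwise. Every reachable original vertex is reachable along tight edges, so the last step of Algorithm~\ref{alg:driver} returns a shortest-path tree.

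A record is inserted because of an entry or exit, because a checkpoint removes sources from an input group, or because a new group is formed. Lemmas~\ref{lem:entries} and~\ref{lem:groups} therefore give
\[
R+I=O(\Gamma\Delta\lambda+k^5A).
\]
By \eqref{eq:gamma} and Lemma~\ref{lem:paid},
\[
\Gamma\Delta\leq N\Delta\lambda+HY+A.
\]
By \eqref{eq:abort}, the terms containing $A$ are $O(R/k^3)$. For large $k$ they can be moved to the left side. This yields
\begin{equation}\label{eq:R}
R+I+k^5A=O(N\Delta\lambda^2+HY\lambda).
\end{equation}
Since $Y\leq N$, this bound is less than $N^2\leq M^H$ for large $n$. The top call does not abort.

Proposition~\ref{prop:blocks} bounds the worklist time by $O(\lambda(R+I))$. Lemma~\ref{lem:entries} bounds the work of entries and exits by $O(\Gamma\Delta\lambda^2+k^5\lambda A)$, and Lemma~\ref{lem:searchcost} gives no larger a bound for the searches. Making the lists $E(v)$ takes $O(\Gamma\Delta)$ time. Settling vertices and advancing anchor pointers take $O(N\Delta)$ further time. With \eqref{eq:R}, the total is
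\[
O(m+N\Delta\lambda^3+HY\lambda^2).
\]
Lemma~\ref{lem:bad} gives $\mathbb E[HY]\leq k^4\cdot2N/k=2N\Delta$. Finally, $N\Delta=O(m+n\log^{3/4}n)$ and $\lambda=O(\log\log n)$, which proves \eqref{eq:main}.
\end{proof}

\section{Comparison with earlier bounds}\label{sec:compare}
Let $d=\Theta(\log^\alpha n)$ for fixed $0<\alpha<1$. Each bound then has the form $n(\log n)^{\beta+o(1)}$, with $\beta$ as follows.
\begin{center}
\begin{tabular}{lccc}
\toprule
Bound & $\beta$ & $\alpha=1/2$ & $\alpha=3/4$\\
\midrule
Dijkstra with Fibonacci heaps & $1$ & $1$ & $1$\\
Duan et al., \eqref{eq:dmsy} & $\alpha+1/2$ & $1$ & $5/4$\\
C-HD, as reported, \eqref{eq:chd} & $(\alpha+2)/3$ & $5/6$ & $11/12$\\
Theorem~\ref{thm:main} & $\max\{\alpha,3/4\}$ & $3/4$ & $3/4$\\
\bottomrule
\end{tabular}
\end{center}
For $1/4<\alpha<1$, the least earlier exponent is $(\alpha+2)/3$. It exceeds ours by $(\alpha-1/4)/3$ when $\alpha\leq3/4$, and by $2(1-\alpha)/3$ when $\alpha\geq3/4$. Both differences are positive, which proves Corollary~\ref{cor:powers}. The earlier bounds in the table are deterministic, whereas ours is an expected bound.

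The bounds of Grishin and Zabokritskiy~\cite{GZ} improve on \eqref{eq:dmsy} when $d\log(2+d)=o(\log\log n)$. That range is disjoint from the one treated here.

Dividing by $m$ gives a second comparison. The three earlier bounds cost at least $(\log n)/d$, $\sqrt{\log n}$ and $((\log n)/d)^{2/3}$ per edge, respectively. None is $(\log\log n)^{O(1)}$ unless $d\geq\log n/(\log\log n)^{O(1)}$. Our cost per edge is $O((\log\log n)^3)$ for all $d\geq\log^{3/4}n$.

\section{Conclusion}\label{sec:conclusion}
For exact directed SSSP with arbitrary nonnegative real weights, the vertex term of Fredman and Tarjan can be lowered from $n\log n$ to $n\log^{3/4}n$, at the price of a factor $(\log\log n)^3$ on the whole bound. The reason is that a vertex with many edges still to be used has many neighbors in the current distance interval, and sampled neighbors can pay for its place in the worklist.

Three questions remain. The first is whether $O(m+n\log^{1-c}n)$ time is possible for some $c>0$. The second is whether the exponent $3/4$ can be lowered or the sampling removed; the exponent arises from paying $k^2$ for each of about $k$ edges per vertex. The third is the sparse case. There a vertex has too few neighbors to supply anchors, and we do not know how to improve the exponent $1/2$.

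\appendix
\section{Ordered blocks}\label{app:blocks}
We prove Proposition~\ref{prop:blocks}. Each block is a doubly linked list with a size and a separator. Blocks are created and removed only in the front segment. We can therefore keep the sequence in an array used as a stack, and find the block of a key by binary search. A split uses linear-time selection~\cite{BFPRT}, with the median key as the new separator.

When a call at level $j$ aborts, it goes through its blocks in order. It appends a block to the preceding result if their combined size is at most $M^j/2$, and otherwise starts a new result. A result keeps the separator of its last block. This takes constant time per block. Any two consecutive results have more than $M^j/2$ records together, so $r$ records produce at most $1+4r/M^j$ blocks.

\medskip\noindent\textbf{Insertions during a call.}
An entry or exit inserts $O(\Delta)$ records, so settling a vertex inserts $O(\Delta^2)\leq M$ records. For each input record, the failed searches of a call reach at most $3k^2$ vertices. The steps before the loop and the return step together insert $O(k^2\Delta^2)=O(k^8)\leq M$ records per input record.

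Let $Z_j$ be the largest number of insertions during a call at level $j$, and put $Z_0=M$. The insertion count is tested before each child, so $Z_j\leq2M^{j+1}+Z_{j-1}$. Hence $Z_j\leq3M^{j+1}$. A call at level $j$ therefore never owns more than $4M^{j+1}$ records.

\medskip\noindent\textbf{Splits.}
Give a block of size $r$ owned by a call at level $j$ the potential
\[
r\max\{0,\log(2r/M^{j-1})\},
\]
and give an empty block potential zero. By the size bound, an insertion raises the potential by $O(\lambda)$. A deletion does not raise it. Passing a block to a child raises it by $O(\lambda)$ per input record.

An abort does not raise the potential. A result made by concatenation has potential zero in the parent, and any other block is measured against a larger threshold. A split applies to a block with $r>M^{j-1}$ and $r\geq2$. Both parts have at most $2r/3$ records, so the potential falls by at least $r\log(3/2)$. All splits thus take $O(\lambda(R+I))$ time.

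\medskip\noindent\textbf{The number of blocks.}
A call at level $j$ has at most $Z_j/M^j\leq3M$ aborted children. Each returns at most $4M^j$ records, in $O(M)$ blocks. The potential that this call receives from its input, insertions and aborted children is $O(\lambda M^{j+1})$. Each of its splits uses $\Omega(M^{j-1})$ of this potential, so it makes $O(\lambda M^2)$ splits.

The stack therefore has $O(H\lambda M^2)=k^{O(1)}$ blocks at all times. An insertion or deletion takes $O(\lambda)$ time, and there are at most $R$ deletions.

It remains to pay for handling whole blocks. An aborted call at level $j$ that contains $z$ insertions returns at most $M^j+z$ records, in $O(1+z/M^j)$ blocks. The values $z$ at one level sum to at most $R$, and there are at most $I$ calls. Summing over levels, aborts produce $O(I+R)$ blocks. Every other block, apart from the initial one, is produced by a split. Apart from splitting, a block takes constant time when it is produced, passed to a child, concatenated or discarded. This proves the proposition. \qed

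\end{document}
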